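\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=25cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cP}{\mathcal P}
\newcommand{\Tens}{\operatorname{Tens}}

\begin{document}

\title{Asymptotic saturation of the\\ generalized triangle inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider three dominant weights of a simply laced group which satisfy the generalized triangle inequalities and whose sum lies in the root lattice. We show that every sufficiently large multiple of this triple admits a tensor invariant, with a threshold depending only on the group. It follows that the tensor product semigroup is subject to no congruence other than the root lattice condition. For $E_8$ this proves a conjecture of Kapovich and Millson. Among all simple groups, the property holds exactly when the Dynkin diagram has no double edge. The geometric reason is that, in the simply laced case, a generic triangle with prescribed side lengths has connected stabilizer modulo the center.
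\end{abstract}

\section{Introduction}

Let $G$ be a simply connected complex simple group with maximal compact subgroup $K$. The vector valued side lengths of triangles in $G/K$, or in a thick Euclidean building with the same Weyl group, form a convex polyhedral cone $\cP$ \cite{KLM1,KLM2}. It is cut out by the {\em generalized triangle inequalities}, which are known even for the exotic buildings of rank 2 \cite{RC,BeK}. This paper is about their arithmetic side:

{\em Which integral solutions of the triangle inequalities come from tensor products?}

For a triple $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of dominant weights put
$$c(\lambda)=\dim\,(V_{\lambda_1}\otimes V_{\lambda_2}\otimes V_{\lambda_3})^G,\qquad \Tens(G)=\{\lambda\mid c(\lambda)\neq0\}.$$
The set $\Tens(G)$ is a finitely generated semigroup which spans the cone $\cP$ (see \cite{KLM3,Ku}). It lies in the lattice $\Lambda$ of triples of weights whose sum belongs to the root lattice $Q$. We call a point of $(\Lambda\cap\cP)\setminus\Tens(G)$ a {\em hole}.

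Knutson and Tao \cite{KT} proved that there are no holes in type $A$. The {\em saturation conjecture} of Kapovich and Millson \cite[Conj.~1.4(1)]{KM1} predicts the same for all simply laced groups. It was verified for $Spin(8)$ in \cite{KKM}, and a proof for all $Spin(2n)$ is given in the recent preprint \cite{OAI}. In types $B$, $C$ and $G_2$ there are holes, but $2\lambda\in\Tens(G)$ for all $\lambda\in\Lambda\cap\cP$ \cite{BK,HS,KM1}.

Much less is available for $E_6$, $E_7$, $E_8$ and $F_4$. Let $e$ be the least common multiple of the coefficients of the highest root. Then $e^2\lambda\in\Tens(G)$ for all $\lambda\in\Lambda\cap\cP$ \cite[Thm.~1.1]{KM2}, and some translate of $\cP$ contains no holes \cite[Thm.~1.2]{KM1}. These results leave room for a whole residue class of holes on a face of $\cP$, which is how saturation fails for $Sp(4)$. Kapovich and Millson showed that $\Tens(G)$ is always a finite union of sets defined by linear inequalities and congruences. They conjectured that no congruences are needed if the weight lattice equals $Q$, that is, for $G_2$, $F_4$ and $E_8$, and they proved this for $G_2$ \cite[Conj.~1.4(3)]{KM1}.

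We determine the groups for which additional congruences occur. Let $n_G$ be the number of positive roots.

\begin{thm}\label{thm:intro}
Suppose that $G$ is simply laced or of type $G_2$.
\begin{enumerate}
\item[(a)] If $\lambda\in\Lambda\cap\cP$, then $k\lambda\in\Tens(G)$ for every integer $k\geq e^3n_G$.
\item[(b)] There are finitely many rational affine subspaces, none through the origin, such that the holes are exactly the points of $\Lambda\cap\cP$ on these subspaces. In particular, $\Tens(G)$ is the intersection of $\Lambda$ with a finite union of rational polyhedra.
\end{enumerate}
Both statements fail for the remaining simple groups. For $F_4$, statement (a) holds for all even $k\geq 2e^3n_G$.
\end{thm}

Thus the conjecture on congruences is true for $E_8$. It is false for $F_4$, for the simple reason that $F_4$ has a Levi subgroup of type $B_2$. Kapovich and Millson also ask whether the optimal saturation factor is 1 for simply laced groups and 2 otherwise \cite[Question 1.3]{KM2}. The theorem confirms the asymptotic form of this expectation for $E_6$, $E_7$, $E_8$ and $F_4$, on every face of $\cP$. We do not prove the saturation conjecture itself, that is, the case $k=1$, except on rays with bounded multiplicities (Corollary~\ref{cor:rigid}).

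Theorem~\ref{thm:intro} comes from a statement about symmetries of triangles. By a triangle we mean three elements of $i\,\mathrm{Lie}(K)$ with sum zero. A generic triangle with given side lengths is {\em principal} in the sense of Section~\ref{sec:principal}.

\begin{thm}\label{thm:connected}
Let $G$ be a connected complex reductive group whose simple factors have type $A$, $D$ or $E$. The stabilizer $S$ of a principal triangle satisfies $S=Z(G)\,S^0$.
\end{thm}

The side lengths may be singular or lie on the boundary of $\cP$, and $S$ may have positive dimension.

As in \cite{RC}, we study the side lengths by deforming a triangle. A symmetry of a principal triangle survives all small deformations which keep the side lengths. If Theorem~\ref{thm:connected} fails, we find such a symmetry of prime order with semisimple centralizer $H$. The triangle then has no more deformations in $G$ than in $H$. This imposes numerical conditions on the centralizers of the three sides, and we show that the few solutions do not come from triangles. The comparison of deformation spaces for a group and its subgroups is familiar from the work of Larsen, Lubotzky and Marion on triangle groups \cite{LLM}. Generic stabilizers on powers of a flag variety, without a stability condition, were studied in \cite{BGS}.

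The proof does not use \cite{OAI} and requires no computer calculation. For $G_2$ we rely on \cite{KM1}.

\section{Preliminaries}

Until Section~\ref{sec:holes}, $G$ may be any connected complex reductive group. We identify weights with elements of $i\,\mathrm{Lie}(K)$ by a rational invariant scalar product.

\subsection{Triangles}

A {\em triangle} is a triple $x=(x_1,x_2,x_3)$ in $i\,\mathrm{Lie}(K)$ with $x_1+x_2+x_3=0$. Its {\em side lengths} $\lambda_i$ are the dominant representatives of the orbits $Kx_i$. We always assume that they are rational.

Let $\fl_i$ be the centralizer of $x_i$ in $\fg$. It is a Levi factor of the parabolic subalgebra $\fp_i$ spanned by the nonnegative eigenspaces of $\operatorname{ad}x_i$. The {\em stabilizer} $S$ of $x$ is the common centralizer of the $x_i$ in $G$. It is the complexification of $S\cap K$, and we write $\fs$ for its Lie algebra.

We regard $x$ as a point of
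$$X=Kx_1\times Kx_2\times Kx_3=G/P_1\times G/P_2\times G/P_3 .$$
If $\lambda$ is integral, it defines an ample $G$-line bundle $L$ on $X$ with $\dim H^0(X,L^k)^G=c(k\lambda)$. The triangles in $X$ are the zeros of the moment map. By the theory of Kempf and Ness (see \cite{Ki}), the closed $G$-orbits in the semistable locus are the orbits through triangles, and each contains a single $K$-orbit of triangles. Moreover,
\begin{equation}\label{eq:stab}
P_1\cap P_2\cap P_3=S .
\end{equation}
A triangle with side lengths $\lambda$ exists if and only if $\lambda\in\cP$ \cite{KLM1}.

\subsection{Triples of matrices}

By a {\em triple} on a vector space $U$ we mean three diagonalizable endomorphisms $b_i$ with sum zero. Let $U^b$ be their common kernel, and let $m_i(a)$ be the multiplicity of $a$ as an eigenvalue of $b_i$. The next lemma is the additive form of Scott's inequality \cite{Sc}.

\begin{lem}\label{lem:scott}
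The number $h(U):=\dim U-\sum_i\dim\ker b_i+\dim U^b+\dim (U^*)^b$ is nonnegative.
\end{lem}
\begin{proof}
It is the dimension of the middle cohomology of the complex $U\to\bigoplus_i b_iU\to U$, with maps $u\mapsto(b_1u,b_2u,b_3u)$ and summation.
\end{proof}

A triangle gives a Hermitian, hence completely reducible, triple on every representation of $G$. For a triangle in $\so(U)$ or $\mathfrak{sp}(U)$, the centralizer in the isometry group of $U$ is a product of orthogonal, symplectic and general linear groups of the multiplicity spaces. In the case of $\so(U)$, the orthogonal factors belong to the {\em orthogonal} irreducible summands, that is, to those with an invariant symmetric form. Such a summand is trivial or has dimension at least 3.

\begin{cor}\label{cor:scott}
\begin{enumerate}
\item[(a)] If $S$ is finite, then $\sum_i\dim(\fl_i\cap\fa)\leq\dim\fa$ for each simple ideal $\fa$ of $\fg$. In particular, no $\fl_i$ contains $\fa$.
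\item[(b)] A triangle in $\mathfrak{sl}(U)$ with finite stabilizer is irreducible on $U$. For a triangle in $\so(U)$ with finite stabilizer, all irreducible summands of $U$ are orthogonal and $\sum_i\dim\ker x_i\leq \dim U+2$.
\item[(c)] Consider a triple on $W$ with multiplicities $m_i'$, and a Hermitian triple on $U$ with multiplicities $m_i$. If all irreducible summands of $U$ have dimension greater than $\dim W$, then $\sum_{i,a}m_i(a)m_i'(a)\leq\dim U\dim W$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:scott} to $\fa$, to $U$ and to $\operatorname{Hom}(W,U)$. In (b) use also the description of the centralizer, which shows that the trivial summand occurs at most once.
\end{proof}

We need two special cases of Crawley-Boevey's solution of the additive Deligne--Simpson problem.

\begin{thm}[\cite{CB1,CB2}]\label{thm:CB}
\begin{enumerate}
\item[(a)] If an irreducible triple on $U$ satisfies $\sum_{i,a}m_i(a)^2=(\dim U)^2$, then the greatest common divisor of the $m_i(a)$ is 1.
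\item[(b)] For the multiplicities $(1,1),(1,1),(1,1)$, and for the multiplicities $(2,2),(2,1,1),(1,1,1,1)$, every choice of eigenvalues with total trace zero is realized by a triple.
\end{enumerate}
\end{thm}

In (a) the multiplicities define an isotropic root of a star shaped quiver, and the criterion of \cite[Thm.~1]{CB2} excludes divisible isotropic roots. In (b) they define the highest roots of $D_4$ and $E_7$, and \cite[Thm.~3.3]{CB1} applies to the indecomposable representation of that dimension.

\subsection{The spinor variety}

Let $Y$ be the closed orbit of $Spin(16)$ in the projective space of a half-spin representation. Its Schubert classes $\sigma_\nu$ are indexed by strict partitions with parts at most 7, and they multiply like the Schur $P$-functions \cite{Pr}. The class dual to $\sigma_\nu$ is indexed by the complement $\nu^\vee$ of $\nu$ in $\{1,\dots,7\}$. A nonzero product stays nonzero if a partition is replaced by one contained in it.

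\begin{lem}\label{lem:schubert}
We have $\sigma_{321}\,\sigma_\mu\,\sigma_\nu\neq0$ in the following cases:
\begin{enumerate}
\item[(a)] $\mu=54$, $|\nu|\leq13$ and $\nu\neq7321$;
\item[(b)] $\mu=621$ and $\nu\in\{642,652,732\}$, or $\mu=432$ and $\nu=642$;
\item[(c)] $\mu=73$ and $\nu\in\{542,632,641\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\delta=(3,2,1,0)$. For a partition $\kappa$ with at most four parts, the coefficient of $P_{\kappa+\delta}$ in $P_\delta P_\mu$ equals the coefficient of the Schur function $s_\kappa$ in $P_\mu$ \cite[\S\S8--9]{St}. So if $\nu^\vee=\kappa+\delta$, it suffices to find in $P_\mu$ a Schur function whose shape is contained in $\kappa$. The expansion of $P_\mu$ is invariant under transposition of shapes. Up to transposition, the rule in \cite[Thm.~9.3]{St} gives the shapes
\begin{align*}
P_{54}&:\ 54,\ 531,\ 5211,\ 51111,\ 441,\ 432,\ 4311,\\
P_{621}&:\ 621,\ 531,\ 522,\ 5211,\ 432,\ 4311 .
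\end{align*}
It also shows that $P_{432}$ contains $s_{432}$ and that $P_{73}$ contains $s_{4321}$.

In (a) we may assume $|\nu|=13$, because $732\subset742$ and $6321\subset6421$. For $\nu=76$ we use $\sigma_{76}\sigma_{54}=\sigma_{7654}$. The other cases are $\nu=751$, $742$, $652$, $643$, $6421$, $5431$. They give $\kappa=3222$, $3321$, $4221$, $4311$, $432$, $441$, all of which occur in $P_{54}$. In (b), $\nu=642$, $652$, $732$ give $\kappa=4321$, $4221$, $3331$. The first contains $4221$ and $432$, and the last contains $3321$. In (c) we get $\kappa=4421$, $4331$, $4322$, and all three contain $4321$.
\end{proof}

\section{Principal triangles}\label{sec:principal}

The {\em slice} at a triangle $x$ is the $S$-module $N=T_xX/\fg x$. Since $T_xX=\bigoplus\fg/\fp_i$, we have in the representation ring of $S$
\begin{equation}\label{eq:slice}
N+N^*=\fg-\fl_1-\fl_2-\fl_3+2\,\fs .
\end{equation}
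Write $N=N^S\oplus N'$. We call $x$ {\em principal} if every $S$-invariant polynomial on $N'$ is constant. By Luna's slice theorem \cite{Lu}, this holds for the triangles over a dense open subset of $X/\!/G$. Hence every rational point of $\cP$ is the triple of side lengths of a principal triangle.

\begin{lem}\label{lem:centralizer}
Let $x$ be principal, let $C\subset S\cap K$ be a subgroup contained in a torus, and put $H=Z_G(C)^0$. Then $x$ is a principal triangle for $H$.
\end{lem}
\begin{proof}
The $x_i$ lie in $\fh$, their stabilizer in $H$ is $S\cap H$, and the slice for $H$ is $N^C=N^S\oplus N'^C$. A representation has only constant invariants if and only if its moment map vanishes only at the origin. The moment map of $S$ sends $N'^C$ to $\fs^C=\fs\cap\fh$. So on $N'^C$ it agrees with the moment map of $S\cap H$.
\end{proof}

We prove Theorem~\ref{thm:connected} by induction on $\dim G$. The statement depends only on the adjoint group, and a triangle in a product is principal if and only if its components are. It therefore suffices to treat one simple group of each type.

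\section{The classical groups}

Stabilizers of triangles in $GL(n)$ are connected, which settles type $A$. Type $D$ rests on the following observation.

\begin{lem}\label{lem:orthogonal}
Let $U$ and $U'$ be non-isomorphic, nontrivial, orthogonal irreducible Hermitian triples. Then $h(\operatorname{Sym}^2U)>0$ and $h(U\otimes U')>0$.
\end{lem}
\begin{proof}
Put $u=\dim U$, $q=\sum_{i,a}m_i(a)^2$ and $z=\sum_im_i(0)$, and define $u',q',z'$ likewise. Note that $m_i(a)=m_i(-a)$. Since $U$ and $\bigwedge^2U$ have no invariant vectors, Lemma~\ref{lem:scott} gives
\begin{equation}\label{eq:orth}
h(U)=u-z\geq0,\qquad 2h({\textstyle\bigwedge^2}U)=u^2-u-q+z\geq0 .
\end{equation}
Hence $q\leq u^2$, and $2h(\operatorname{Sym}^2U)=u^2+u-q-z+4>0$.

Suppose that $h(U\otimes U')=uu'-\sum m_i(a)m_i'(a)$ vanishes. By the Cauchy--Schwarz inequality, $q=u^2$, $q'=u'^2$, and the two multiplicity functions are proportional. By Theorem~\ref{thm:CB}(a) they are equal. So $U$ and $U'$ are two triangles in $\so(u)$ with the same spectra, and both inequalities in \eqref{eq:orth} are equalities.

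No side is zero, by irreducibility. Since $z=u$, at most one side is invertible. The $SO(u)$-orbit of a non-invertible side is determined by its spectrum. After conjugating $U'$ by an element of $O(u)$, both triangles therefore lie in the same variety $X$. Their slices vanish, because $2\dim N=h(\bigwedge^2U)=0$. Thus both lie in the open orbit of $X$. They are then conjugate, a contradiction.
\end{proof}

\begin{prop}\label{prop:D}
Theorem~\ref{thm:connected} holds for $G=SO(2n)$.
\end{prop}
\begin{proof}
Let $U_1,\dots,U_J$ be the distinct nontrivial orthogonal irreducible summands of $\C^{2n}$, with multiplicity spaces $M_j$. Let $M_0$ be the multiplicity space of the trivial summand. The centralizer $S^+$ of $x$ in $O(2n)$ is the product of $\prod_{j\geq0}O(M_j)$ and a connected group.

Equation \eqref{eq:slice} holds for $S^+$. Decompose $\fg$ into summands $E\otimes R$, where $x$ acts on $E$ and $S^+$ acts on $R$. Then $N+N^*=\sum h(E)R$. Among the summands are $\operatorname{Sym}^2U_j\otimes\bigwedge^2M_j$ and $(U_j\otimes U_k)\otimes(M_j\otimes M_k)$ for $1\leq j<k$. The $S^+$-modules $\bigwedge^2M_j$ and $M_j\otimes M_k$ are zero or irreducible, and they carry nondegenerate invariant quadratic forms. By Lemma~\ref{lem:orthogonal} they embed in $N$. As $x$ is principal, $S$ acts trivially on them.

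Let $g\in S$ have components $g_j\in O(M_j)$. It follows that either $g_1,\dots,g_J$ all equal the same scalar $\pm1$, or $J=1$ and $g_1\in SO(2)$. Replacing $g$ by $-g$ if necessary, we get $\det g_j=1$ for all $j\geq1$. Then $\det g=1$ gives $\det g_0=1$, so $g\in S^0$.
\end{proof}

\section{The exceptional groups}

In Sections~\ref{sec:prime}--\ref{sec:D8}, $G$ is simply connected of type $E_6$, $E_7$ or $E_8$, with center $Z$. We assume Theorem~\ref{thm:connected} for groups of smaller dimension. We suppose that $x$ is a principal triangle and that some $\gamma\in S\cap K$ does not lie in $ZS^0$, and we derive a contradiction. The centralizer $H$ of $\gamma$ is a proper connected subgroup of $G$.

\subsection{Symmetries of prime order}\label{sec:prime}

\begin{lem}\label{lem:prime}
The group $H$ is semisimple, $S\cap H=Z(H)=Z\langle\gamma\rangle$, and $\gamma$ has prime order $p$ modulo $Z$.
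\end{lem}
\begin{proof}
If $S\cap H$ is infinite, it contains a circle $C\subset K$. The proper Levi subgroup $M=Z_G(C)$ contains $\gamma$. By Lemma~\ref{lem:centralizer} and induction, $\gamma\in Z(M)S^0$. But $Z(M)=Z\cdot Z(M)^0\subset ZS^0$, a contradiction. Thus $S\cap H$ is finite. It contains $Z(H)$, so $H$ is semisimple, and induction gives $S\cap H=Z(H)$.

It follows that $\gamma$ is conjugate to the exponential of a vertex of the fundamental alcove. Let $d$ be the corresponding coefficient of the highest root. Then $Z(H)/Z$ is cyclic of order $d$ and generated by $\gamma$, and all $d$-th roots of unity are eigenvalues of $\gamma$ on $\fg$.

If a prime $p$ divides $d$ properly, then $H'=Z_G(\gamma^p)$ lies strictly between $H$ and $G$. By induction $\gamma\in Z(H')(S\cap H')^0$, so $\gamma$ centralizes a maximal torus of $(S\cap H')^0$. This torus is trivial because $S\cap H$ is finite. Hence $\gamma\in Z(H')$, which contradicts $H'\neq H$.
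\end{proof}

\begin{lem}\label{lem:torus}
The group $S^0$ is a torus, and $S$ acts trivially on $N$. If $\dim S=(p-1)s$, then $p^s$ divides $|Z|$. If $s>0$, then $\gamma$ is conjugate to $z\gamma$ for some $z\neq1$ in $Z$.
\end{lem}
\begin{proof}
The element $\gamma$ fixes no nonzero vector of $\fs$. An automorphism of a nonzero semisimple Lie algebra always has nonzero fixed vectors, so $S^0$ is a torus.

Suppose that $N'\neq0$, and let $\ell$ be a linear form on $N'$ which is a weight vector for $S^0$. The weight of $\prod_{j=0}^{p-1}\gamma^j\ell$ is fixed by $\gamma$, hence zero. So $S^0$, and therefore also $S$, has nonconstant invariants on $N'$. This is impossible for a principal triangle.

The fixed group of $\gamma$ in $S^0$ has order $\det(1-\gamma|_{\fs})=p^s$ and lies in $Z(H)$. It lies in $Z$, since any other element of $Z(H)$ generates $Z(H)/Z$, while $\gamma\notin ZS^0$. Finally, every element of $S^0$ is a commutator $t\gamma t^{-1}\gamma^{-1}$ with $t\in S^0$. This gives the last claim.
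\end{proof}

For a $\gamma$-invariant subspace $\fa\subset\fg$ define
$$m(\fa)=\frac{\dim\fa-\dim\fa^\gamma}{p-1},\qquad \tau(\fa)=\dim\fa^\gamma-m(\fa).$$
Thus $\dim\fa=p\,m(\fa)+\tau(\fa)$, and $\tau(\fa)$ is the average trace of $\gamma,\dots,\gamma^{p-1}$ on $\fa$. From now on we write $m_i=m(\fl_i)$ and $\tau_i=\tau(\fl_i)$. Equation \eqref{eq:slice}, Lemma~\ref{lem:torus} and Corollary~\ref{cor:scott}(a) for $H$ yield
\begin{equation}\label{eq:num}
m_1+m_2+m_3=m(\fg)+2s,\qquad \tau_1+\tau_2+\tau_3\leq\tau(\fg)-2s .
\end{equation}
Also, $\fl_i^\gamma=\fl_i\cap\fh$ is a Levi subalgebra of $\fh$ which contains no simple ideal of $\fh$. The extended Dynkin diagrams leave ten cases:
$$
\begin{array}{c|c|cccc|ccccc}
p&5&3&3&3&3&2&2&2&2&2\\ \hline
G&E_8&E_6&E_7&E_8&E_8&E_6&E_7&E_8&E_7&E_8\\
H&A_4^2&A_2^3&A_5A_2&A_8&E_6A_2&A_5A_1&D_6A_1&E_7A_1&A_7&D_8\\
m(\fg)&50&27&45&84&81&40&64&112&70&128\\
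\tau(\fg)&-2&-3&-2&-4&5&-2&5&24&-7&-8
\end{array}
$$
Note that $s=0$ for $E_8$.

\subsection{Traces on Levi subalgebras}

The element $\gamma$ acts on each $\fl_i$ by an inner automorphism. Hence $\tau_i$ is the dimension of the center of $\fl_i$ plus the sum of $\tau$ over its simple ideals.

\begin{lem}\label{lem:traces}
Let $\gamma$ be an inner automorphism of a simple Lie algebra $\fa$ with $\gamma^p=1$, where $p\in\{2,3,5\}$.
\begin{enumerate}
\item[(a)] In type $A_{k-1}$ we have $\tau\geq-1$, and $\tau\geq0$ unless $p$ divides $k$. For $p=2$ we have $\tau=(a-b)^2-1$, where $a+b=k$ and $\fa^\gamma$ has type $A_{a-1}A_{b-1}$.
\item[(b)] In type $D_k$ we have $\tau\geq0$ for odd $p$. For $p=2$, either $\fa^\gamma=\gl(k)$ and $\tau=k$, or $\fa^\gamma=\so(2a)\oplus\so(2b)$ and $\tau=2(a-b)^2-k$.
\item[(c)] In type $E_6$ we have $\tau>0$ for $p=5$. For $p=3$, either $\tau=-3$ (type $A_2^3$) or $\tau\geq3$. For $p=2$, either $\tau=-2$ (type $A_5A_1$) or $\tau\in\{14,78\}$.
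\item[(d)] In type $E_7$ we have $\tau>0$ for $p=5$. For $p=3$, either $\tau=-2$ (type $A_5A_2$) or $\tau\geq7$. For $p=2$, either $\tau=-7$ (type $A_7$), or $\tau=5$ (type $D_6A_1$), or $\tau\in\{25,133\}$.
\end{enumerate}
The types in parentheses are those of $\fa^\gamma$.
\end{lem}
\begin{proof}
In (a), lift $\gamma$ to $g\in GL(k)$ with $g^p=1$ and multiplicities $k_1,\dots,k_p$. Then $(p-1)(\tau+1)=p\sum k_j^2-k^2\geq r(p-r)$, where $r$ is the residue of $k$ modulo $p$. In (b), for odd $p$, lift $\gamma$ to $g\in SO(2k)$ with $g^p=1$ and put $t_j=\operatorname{tr}g^j$. Then $4\tau=(t_1-\frac12)^2+(t_2-\frac12)^2-\frac12$ is an integer, hence nonnegative.

The rest is read off from the classification of automorphisms of finite order \cite[\S8.6]{Ka}. One labels the extended Dynkin diagram by nonnegative integers with weighted sum $p$, and the nodes labelled zero form the diagram of $\fa^\gamma$. For $p=5$ this gives $\dim\fa^\gamma\geq16$ in $E_6$ and $\dim\fa^\gamma\geq27$ in $E_7$.
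\end{proof}

We name a Levi subalgebra by the type of its semisimple part. The following facts are obtained by listing the subdiagrams of the Dynkin diagrams.
\begin{enumerate}
\item[(L1)] In a Levi subalgebra, the number of ideals $A_{k-1}$ with $p\mid k$ is at most the dimension of the center. The only exceptions, in which it is larger by one, are $A_2^2A_1\subset E_6$ for $p=3$, and $A_5A_1$, $A_3A_2A_1$, $A_3A_1^2$, $A_2A_1^3$, $A_1^4\subset E_7$ for $p=2$.
\item[(L2)] The proper Levi subalgebras of $E_7$ of dimension greater than 39 are $E_6$, $D_6$, $A_6$, $D_5A_1$, $D_5$. None has dimension 35. Dimension 33 gives $A_4A_2$ and $D_4A_1$, and dimension 17 gives $A_2A_1^2$.
\item[(L3)] The proper Levi subalgebras of $E_8$ of dimension greater than 54 are $E_7$, $D_7$, $E_6A_1$, $E_6$, $D_6$, $A_7$, of dimensions 134, 92, 82, 80, 68, 64. None has dimension 44 or 46. Dimension 32 gives $A_4A_1^2$, $A_3^2$ and $D_4$. Those of dimension 20 or 22 have only ideals of type $A$, including an $A_2$ or an $A_3$.
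\end{enumerate}

\subsection{Symmetries of odd order}

\begin{prop}
The prime $p$ is not odd.
\end{prop}
\begin{proof}
We combine \eqref{eq:num} with Lemma~\ref{lem:traces} and (L1).

{\em The case $A_4^2\subset E_8$.} All $\tau_i$ are nonnegative, but their sum is at most $-2$.

{\em The case $A_2^3\subset E_6$.} We have $\tau_i\geq-1$, with equality only for $A_2^2A_1$ and $m_i=7$. Since $\sum\tau_i\leq-3$, we get $\sum m_i=21<27$.

{\em The case $A_5A_2\subset E_7$.} Some $\tau_i$ is negative, so $\fl_i=E_6$ and $\fl_i^\gamma=A_2^3$. Such a Levi subalgebra of $\fh$ contains the ideal $A_2$ of $\fh$, which is impossible.

{\em The case $A_8\subset E_8$.} The pairs $(m,\tau)$ with $\tau<0$ are $(45,-1)$ for $E_7$, $(27,-1)$ for $E_6$, and $(28,-2)$ for $E_6A_1$. We need $\sum m_i=84$ and $\sum\tau_i\leq-4$. If some $\tau_i$ is nonnegative, the other two pairs are $(28,-2)$ and $\dim\fl_i=84$, contrary to (L3). Hence all three pairs are $(28,-2)$. Each side then has multiplicities $(3,3,3)$ on $\C^9$. The triple on $\C^9$ is irreducible, and this contradicts Theorem~\ref{thm:CB}(a).

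{\em The case $E_6A_2\subset E_8$.} A Levi subalgebra of $\fh$ which contains no simple ideal of $\fh$ has no summand $A_2^3$ or $A_5A_2$. Therefore all $\tau_i\geq0$. Moreover $\tau_i\geq4$ for $E_6$ and $E_6A_1$, and $\tau_i\geq8$ for $E_7$. Since $\sum\tau_i\leq5$, the type $E_7$ does not occur, and at most one $\fl_i$ contains $E_6$. Now $\sum\dim\fl_i=243+\sum\tau_i$ lies between 243 and 248. By (L3) the dimensions are $92$, $92$, $64$, so two sides have $m_i\geq29$.

A nontrivial eigenspace of $\gamma$ is $\C^{27}\otimes\C^3$. If the $\mathfrak{sl}(3)$-component of $x_i$ is regular, the kernel of $x_i$ on this space has dimension at most 27. So two of the three components are singular. This contradicts Corollary~\ref{cor:scott}(a), as $4+4+2>8$.
\end{proof}

From now on $p=2$. We use a Cartan subalgebra of $\fl_i^\gamma$ for the $i$-th side, and call a root {\em even} or {\em odd} according to the sign of $\gamma$ on its root space.

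\subsection{Involutions centralizing a factor $A_1$}

\begin{prop}
The group $H$ is not of type $A_5A_1$, $D_6A_1$ or $E_7A_1$.
\end{prop}
\begin{proof}
Let $\theta$ be a root of the factor $A_1$, with $|\theta|^2=2$. The parity of a root $\beta$ is that of $\langle\beta,\theta\rangle$. Since $\theta$ is not a root of $\fl_i$, the subalgebra $\fl_i^\gamma$ is the centralizer of $\theta$ in $\fl_i$, hence a Levi subalgebra of $\fl_i$. By Lemma~\ref{lem:traces}, an ideal $D_k$ contributes at least $k$ to $\tau_i$, an ideal $E_6$ at least 14, and an ideal $E_7$ at least 25.

We claim that $\tau_i\geq0$. Otherwise $\fl_i$ is one of the five exceptions in (L1), and $|a-b|\leq1$ in each of its ideals. The projection of $\theta$ to an ideal $A_{a+b-1}$ has squared length $ab/(a+b)$. This is $\frac12,\frac23,1,\frac32$ for $A_1,A_2,A_3,A_5$. In all five cases the sum is at least 2. Thus $\theta$ lies in the span of the roots of the Levi subalgebra $\fl_i$ and is one of them, a contradiction.

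The claim excludes $A_5A_1\subset E_6$. In the other two cases order the sides so that $m_1\geq m_2\geq m_3$.

{\em The case $E_7A_1\subset E_8$.} The type $\fl_i=E_7$ would give $\tau_i\geq26$, which is too large. For the other types of dimension greater than 54 the nonzero values of $m$ are
$$D_7:\ 42,24;\qquad E_6A_1:\ 34,32,2;\qquad E_6:\ 32;\qquad D_6:\ 30,20;\qquad A_7:\ 32,30,24,14.$$
All remaining types have $m\leq27$. So $\sum m_i=112$ forces $m_1=m_2=42$ and $m_3=28$, a value which does not occur.

{\em The case $D_6A_1\subset E_7$.} The trace of $\gamma$ on $\C^{56}$ is $\pm8$, and the nontrivial central element acts there by $-1$. Hence $s=0$ by Lemma~\ref{lem:torus}. The $\tau_i$ are odd with sum at most 5, so each is 1 or 3. By (L2), $m_i\geq20$ is then possible only for $\fl_i=A_6$, with $m_i=24$ and $\fl_i^\gamma=A_3A_2$. From $\sum m_i=64$ we get $m_1=m_2=24$ and $m_3=16$. Again by (L2), $\fl_3=A_4A_2$ and $\fl_3^\gamma=A_2A_1^2$.

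A Levi subalgebra $A_3A_2$ of $\so(12)$ has the block $\so(6)$, and a Levi subalgebra $A_2A_1^2$ has the block $\so(4)$. So the $\so(12)$-components of the sides have kernels of dimensions $6$, $6$, $4$ on $\C^{12}$. This contradicts Corollary~\ref{cor:scott}(b).
\end{proof}

\subsection{The involution of type $A_7$}

\begin{prop}
The case $A_7\subset E_7$ does not occur.
\end{prop}
\begin{proof}
Here $s\leq1$, the odd part of $\fg$ is $\bigwedge^4\C^8$, and $x$ is irreducible on $\C^8$. The type of $\fl_i^\gamma$ gives the multiplicities of $x_i$ on $\C^8$. By Lemma~\ref{lem:traces} and (L1), the cases with $\tau<0$ are the following:
$$
\begin{array}{l|r|r|l||l|r|r|l}
\fl&m&\tau&\text{multiplicities}&\fl&m&\tau&\text{multiplicities}\\ \hline
D_6&36&-5&4,4&D_4&16&-1&2,2,2,2\\
D_5A_1&26&-3&4,2,2&A_3A_2A_1&14&-1&2,2,2,1,1\\
D_4A_1&18&-3&2,2,2,2&A_3A_1^2&12&-1&2,2,1^4\\
E_6&40&-1&6,2&A_2A_1^3&10&-1&2,1^6\\
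D_5&24&-1&4,2,2&A_1^4&8&-1&1^8\\
A_5A_1&20&-1&3,3,1,1&&&&
\end{array}
$$
We need $\sum m_i=70+2s$ and $\sum\tau_i\leq-7-2s$. Order the sides by increasing $\tau_i$. Then $\fl_1$ and $\fl_2$ are in the table. They are not both $D_6$, since this would force $s=1$, $m_3=0$ and $\tau_3\geq7$.

If $\fl_3$ is not in the table, then $s=0$ and $(\tau_1,\tau_2,\tau_3)=(-5,-3,1)$, with $m_3=8$ or 16. By (L2), $\fl_3$ is $A_2A_1^2$ with multiplicities $(2,1^6)$, or $A_4A_2$ with multiplicities $(3,2,2,1)$. The type $D_4A_1$ with $\tau=1$ is impossible, because $A_7$ has no Levi subalgebra $A_1^5$. Together with the solutions inside the table, we obtain these triples $(\fl_1,\fl_2,\fl_3)$:
\begin{enumerate}
\item[(i)] $(D_6,D_4A_1,D_4)$, $(D_6,D_4A_1,D_4A_1)$, $(D_5A_1,D_5A_1,D_4A_1)$;
\item[(ii)] $(D_6,D_5A_1,A_2A_1^2)$, $(D_6,D_5A_1,A_2A_1^3)$, $(D_6,D_5,A_2A_1^3)$, $(D_6,D_4A_1,A_4A_2)$;
\item[(iii)] $(D_6,A_5A_1,A_3A_2A_1)$, $(D_6,D_5A_1,A_1^4)$, both with $s=0$.
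\end{enumerate}

In (i) all multiplicities are even and their squares add up to 64. This contradicts Theorem~\ref{thm:CB}(a).

An odd root is a subset $J\subset\{1,\dots,8\}$ with four elements, and its negative is the complement. It is a root of $\fl_i$ if the eigenvalues of $x_i$ indexed by $J$ have sum zero. Two odd roots are orthogonal if they share two elements. If $J$ meets the blocks of equal eigenvalues in $k_1,k_2,\dots$ elements, its root vector generates the $\fl_i^\gamma$-module $\bigotimes_j\bigwedge^{k_j}$. So the $k_j$ can be read off from the odd part of each ideal of $\fl_i$.

In (ii), choose an odd root in the first named ideal of each $\fl_i$. Up to sign, the numbers $k_j$ are $(2,2)$ for $D_6$, $(2,1,1)$ for $D_5$, $(1,1,1,1)$ for $D_4$ and $(2,1,0,1)$ for $A_4$. For $A_2$ the set $J$ takes one element from the double block and three simple blocks. By Theorem~\ref{thm:CB}(b) there is a triple on $\C^4$ with the selected eigenvalues. The sum in Corollary~\ref{cor:scott}(c) is $16+12+5$ or $16+8+9$. Both equal $33>32$, a contradiction.

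In (iii) we count pairs of eigenvalues with sum zero. There are 16 for $x_1$. We show that there are at least 10 for $x_2$ and at least 4 for $x_3$. Each ideal $A_1$ of $\fl_2$ or $\fl_3$ is given by an odd root $J$ which is a union of blocks.

For $D_5A_1$ this gives the spectrum $(0,0,0,0,b,b,-b,-b)$, with 10 pairs. For $A_5A_1$ it gives $(b,b,b,-3b,b',b',b',-3b')$. An odd root of $A_5$ is orthogonal to $J$, so $\pm2b\pm2b'=0$. Hence $b'=-b$, and there are 10 pairs.

For $A_3A_2A_1$ we may take $J$ to consist of two double blocks. An odd root of $A_3$ meets exactly two double blocks in one element each. By orthogonality these two blocks form $J$. Their eigenvalues are opposite, which gives 4 pairs.

For $A_1^4$ write the four roots as functions $f_1,\dots,f_4:\{1,\dots,8\}\to\{\pm1\}$. They are orthogonal to each other and to the constants. The spectrum of $x_3$ is orthogonal to all of these. The fibers of $(f_j,f_k,f_l)$ have $1\pm t$ elements, where $t$ is the mean of $f_jf_kf_l$. So $t\in\{0,\pm1\}$. If $t=\pm1$ for some choice of three indices, the spectrum sums to zero on each of the four fibers of $(f_j,f_k)$, as required. Otherwise $(f_1,f_2,f_3)$ identifies the eight indices with the vertices of a cube, and $f_4=\pm f_1f_2f_3$. The spectrum is then an even function on the cube, although the eigenvalues are distinct.

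Since $16+10+4>28$, Lemma~\ref{lem:scott} gives a nonzero $\omega\in\bigwedge^2\C^8$ killed by all $x_i$. It is nondegenerate, by irreducibility. Then $\omega\wedge\omega$ is a nonzero element of $\fs$, contrary to $s=0$.
\end{proof}

\subsection{The involution of type $D_8$}\label{sec:D8}

\begin{prop}
The case $D_8\subset E_8$ does not occur.
\end{prop}
\begin{proof}
Here $\fs=0$, and the odd part $V$ of $\fg$ is a half-spin representation. The cases with $\tau<0$ are
$$
\begin{array}{c|cccccccc}
\fl&E_7&D_7&D_6&E_6A_1&D_5A_2&D_5A_1&D_4A_2&D_4A_1\\ \hline
m&70&48&36&42&28&26&20&18\\
\tau&-6&-4&-4&-2&-2&-2&-2&-2
\end{array}
$$
We need $\sum m_i=128$ and $\sum\tau_i\leq-8$. Two of the $\fl_i$ must be in the table, and no three entries form a solution. Hence, after ordering, $(\tau_1,\tau_2,\tau_3)$ is $(-6,-4,0)$, $(-6,-4,2)$, $(-6,-2,0)$ or $(-4,-4,0)$. The dimension $2m_3+\tau_3$ is then determined, and (L3) leaves these triples:
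\begin{enumerate}
\item[(i)] $(E_7,D_7,\fl_3)$ with $\dim\fl_3\in\{20,22\}$ and $\tau_3\leq2$;
\item[(ii)] $(E_7,E_6A_1,D_4)$, $(E_7,E_6A_1,A_3^2)$, $(E_7,D_4A_1,E_6)$, $(E_7,D_5A_1,A_7)$;
\item[(iii)] $(E_7,E_6A_1,A_4A_1^2)$;
\item[(iv)] $(D_7,D_7,A_7)$.
\end{enumerate}
In (ii)--(iv), and for $\fl_1,\fl_2$ in (i), $\gamma$ has the smallest possible trace on every simple ideal.

{\em Odd roots and Schubert varieties.} Let $\pm\xi_1,\dots,\pm\xi_8$ be the eigenvalues of $x_i$ on $\C^{16}$, and let $\alpha=\frac12(\varepsilon_1,\dots,\varepsilon_8)$ be an odd root of $\fl_i$. The numbers $\varepsilon_j\xi_j$ have sum zero. Arrange them as $y_1\geq\dots\geq y_8$ and put
$$\nu_j=\#\{k>j\mid y_j+y_k>0\}.$$
The root space of $\alpha$ is a point of $Y\subset\mathbb P(V)$, and $x_i$ acts on the tangent space there with eigenvalues $-(y_j+y_k)$. So the closure of its orbit under $H\cap P_i$ is a Schubert variety of class $\sigma_\nu$. It is contained in $\mathbb P(V\cap\fp_i)$. By \eqref{eq:stab} the three $\fp_i$ have zero intersection. Consequently:
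\begin{equation}\label{eq:vanish}
\text{for any odd roots of $\fl_1,\fl_2,\fl_3$, the product of the three classes $\sigma_\nu$ is zero.}
\end{equation}

Write $\fl_i^\gamma=\bigoplus_j\gl(n_j)\oplus\so(2t)$. The blocks $\gl(n_j)$ belong to the distinct positive eigenvalues of $x_i$, and the kernel has dimension $2t$. An odd root vector generates a tensor product of exterior powers for the $\gl(n_j)$ and a half-spin module for $\so(2t)$. Note that the latter has dimension 4 for $\so(6)$, and that exactly one ideal of $\so(4)$ acts on it nontrivially. Comparing with the odd parts of the ideals of $\fl_i$, we find the following, where $y$ is given up to order:
$$
\begin{array}{l|l|l|l}
\fl&\fl^\gamma&y&\nu\\ \hline
E_7&\gl(8)&a,a,a,a,-a,-a,-a,-a&321\\
D_7&\gl(4)\oplus\so(8)&b,b,0,0,0,0,-b,-b&54\\
E_6,\ E_6A_1&\gl(6)\oplus\gl(2)&u,u,u,-u,-u,-u,v,-v&621,\ 432\\
D_5A_1&\gl(4)\oplus\gl(2)^2&u,u,-u,-u,v,-v,w,-w&542,\ 632,\ 641\\
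D_4,\ D_4A_1&\gl(2)^4&\pm u_1,\pm u_2,\pm u_3,\pm u_4&642\\
A_7&\gl(4)\oplus\gl(1)\oplus\so(6)&2u,u,0,0,0,-u,-u,-u&73\\
A_3^2&\gl(2)^2\oplus\gl(1)^2\oplus\so(4)&\pm(w,w,u,0,0,-u,u-w,-u-w)&652,\ 732
\end{array}
$$
When several partitions are listed, at least one occurs, depending on the relative sizes of the parameters.

The last two rows need a comment. For $A_7$ with blocks $\gl(4)^2$, and for $A_3^2$ with blocks $\gl(2)^4$, the relation $\sum y_j=0$ would make the eigenvalues of two different blocks equal. So the blocks are as listed. For $A_3^2$, let $w>u>0$ belong to the two blocks $\gl(2)$. Each ideal $A_3$ contains one ideal of $\so(4)$ and the derived algebra of one $\gl(2)$. One ideal thus gives $y=(u,-u,0,0,w,w,v,v')$ with $v+v'=-2w$, and the other gives $|v-v'|=2u$. We get $\nu=652$ from $y$ if $w\geq2u$, and $\nu=732$ from $-y$ if $w<2u$.

{\em Cases (ii)--(iv).} Lemma~\ref{lem:schubert}(b),(c) and \eqref{eq:vanish} exclude (ii). In (iv) the kernels on $\C^{16}$ have dimensions $8$, $8$, $6$, contrary to Corollary~\ref{cor:scott}(b).

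In (i) and (iii) the side $x_1$ is invertible on $\C^{16}$. Hence all irreducible summands of $\C^{16}$ have dimension at least 3. In (iii) the three sides have blocks $\gl(8)$, $\gl(6)$ and $\gl(3)$. Theorem~\ref{thm:CB}(b) gives a triple on $\C^2$ with the corresponding pairs of opposite eigenvalues. As $16+12+6>32$, this contradicts Corollary~\ref{cor:scott}(c).

{\em Case (i).} Since $\tau_3\leq2$, (L1) and (L3) show that $\gamma$ acts nontrivially on an ideal $A_2$ or $A_3$ of $\fl_3$. So $\fl_3$ has two odd roots whose difference is a root. For either of them, $y_j+y_k=0$ for some $j<k$. After replacing the root by its negative if necessary, $|\nu|\leq13$. By \eqref{eq:vanish} and Lemma~\ref{lem:schubert}(a), $\nu=7321$.

The pairs with $y_j+y_k\leq0$ are then those with $j\geq2$ and $k\geq6$. Therefore $y_2+y_6=0$. Put $u=y_2$. On $\C^{16}$ the side $x_3$ has at least five eigenvalues $\geq u$ and at most three eigenvalues $>u$. The side $x_1$ has eigenvalues $\pm a$ with $a>0$. Each of the spectral subspaces $\{x_2\geq0\}$ and $\{x_2\leq0\}$ has dimension 12.

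Testing $x_3=-x_1-x_2$ on a unit vector in $\{x_2\geq0\}\cap\{x_3\geq u\}$ gives $u\leq a$. The subspaces $\{x_1=-a\}$, $\{x_2\leq0\}$ and $\{x_3\leq u\}$ have codimensions $8$, $4$ and at most $3$, so they share a unit vector $v$. Then
$$a\geq u\geq\langle x_3v,v\rangle=a-\langle x_2v,v\rangle\geq a .$$
Hence $x_2v=0$, and $v$ spans an invariant line. This is a contradiction.
\end{proof}

All ten cases are excluded, and Theorem~\ref{thm:connected} is proved.

\subsection{The group $F_4$}

\begin{prop}\label{prop:F4}
For a principal triangle in $F_4$, the group $S/S^0$ has exponent at most 2.
\end{prop}
\begin{proof}
Suppose that $\gamma\in S\cap K$ and $\gamma^2\notin S^0$, and let $H$ be the centralizer of $\gamma$. A proper Levi subgroup has connected center and only classical factors. In classical groups, the component groups of stabilizers have exponent at most 2. So the first argument in the proof of Lemma~\ref{lem:prime} shows that $S\cap H$ is finite. Thus $H$ has type $A_2A_2$ and $\gamma$ has order 3, or $H$ has type $A_3A_1$ and $\gamma$ has order 4.

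By the type $A$ case, $S\cap H=Z(H)=\langle\gamma\rangle$. As in Lemma~\ref{lem:torus}, $S^0$ is a torus. If it were nontrivial, the fixed group of $\gamma$ in it would be a nontrivial subgroup of $\langle\gamma\rangle$ and would contain $\gamma^2$. So $S$ is finite and acts trivially on $N$. By \eqref{eq:slice}, on each nontrivial eigenspace of $\gamma$ the dimensions of the kernels of the $x_i$ add up to the dimension of the eigenspace. By Corollary~\ref{cor:scott}(a), each side has a nonzero component in both ideals of $\fh$.

For order 3 the eigenspace is $\C^3\otimes\operatorname{Sym}^2\C^3$. At most one side is singular in the second factor, and its kernel has dimension at most 9. For the other sides the eigenvalues on $\operatorname{Sym}^2\C^3$ are simple, except possibly for a double zero. Their kernels have dimension at most 4. But $9+4+4<18$.

For order 4 we use the eigenspaces $\C^6\otimes\C^3$ and $\C^4\otimes\C^2$ of $\so(6)\oplus\mathfrak{sl}(2)$. Let a side have eigenvalues $\pm y$ on $\C^2$. Its kernel on the first space has dimension at most 6, so equality holds for all three sides. Hence its eigenvalues on $\C^6$ lie in $\{0,\pm2y\}$. If $2y$ has multiplicity $1$, $2$ or $3$, the centralizer in $\so(6)$ has dimension $7$, $5$ or $9$. By Corollary~\ref{cor:scott}(a), the multiplicity is always 2. The eigenvalues on $\C^4$ are then $2y,0,0,-2y$. So all three sides are invertible on $\C^4\otimes\C^2$, a contradiction.
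\end{proof}

\section{The holes of the tensor product semigroup}\label{sec:holes}

We return to a simply connected simple group $G$.

\subsection{Invariants along a ray}

\begin{lem}\label{lem:ray}
Let $\lambda\in\Lambda\cap\cP$. Suppose that for some triangle $x\in X$ the stabilizer acts trivially on the fiber $L_x$. Then $c(k\lambda)\neq0$ for all sufficiently large $k$.
\end{lem}
\begin{proof}
Choose $f\in H^0(X,L^n)^G$ with $n>0$ and $f(x)\neq0$. The orbit $Gx$ is closed in the affine variety $\{f\neq0\}$ and carries a nonzero invariant section of $L$. Since $G$ is reductive, this section extends to an invariant section on $\{f\neq0\}$. Multiplying by a power of $f$, we obtain a nonzero invariant section of $L^{1+jn}$ on $X$. So the semigroup of all $k$ with $c(k\lambda)\neq0$ contains two coprime numbers.
\end{proof}

\begin{lem}\label{lem:effective}
Let $\lambda\in\Lambda\cap\cP$. The function $j\mapsto c((ej+1)\lambda)$, for $j\geq0$, is a polynomial of degree at most $n_G$. If it is not identically zero, then $c(k\lambda)\neq0$ for all $k\geq e^3n_G$.
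\end{lem}
\begin{proof}
Let $x\in X$ be any triangle, let $\gamma\in S\cap K$, and put $H=Z_G(\gamma)$. Conjugate each side, within $H\cap K$, into a fixed Cartan subalgebra of $\fh$, and let $\mu\in Q$ be the sum of the three resulting weights. Then $\gamma$ acts on $L_x$ by $\mu(\gamma)^{\pm1}$. The weight $\mu$ vanishes on the center of $\fh$, because $\sum x_i=0$. So it is a torsion element of $Q/Q_H$, where $Q_H$ is the root lattice of $H$. Up to conjugacy, $Q_H$ is spanned by a proper subset of the extended Dynkin diagram. The torsion of $Q/Q_H$ has order the greatest common divisor of the coefficients of the omitted nodes, which divides $e$. Hence $\mu(\gamma)^e=1$.

By Kempf's descent lemma \cite[Thm.~2.3]{DN}, $L^e$ descends to an ample line bundle on $X/\!/G$. For large $j$, $c((ej+1)\lambda)$ is therefore the Hilbert polynomial of the sheaf of invariant sections of $L$. Moreover, $k\mapsto c(k\lambda)$ is a quasi-polynomial for all $k\geq1$ \cite{MS}. So our function is a polynomial for all $j\geq0$. Its degree is at most $n_G$, since $c(k\lambda)\leq\dim V_{k\lambda_1}$.

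If the polynomial is not zero, it does not vanish at some $j\leq n_G$. We also have $c(e^2\lambda)\neq0$ by \cite[Thm.~1.1]{KM2}. The semigroup generated by the coprime numbers $e^2$ and $ej+1$ contains every $k\geq(e^2-1)ej$.
\end{proof}

\subsection{Congruences on the faces of $\cP$}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $\lambda\in\Lambda\cap\cP$, and choose a principal triangle $x$ with these side lengths. The group $S^0$ acts trivially on $L_x$ because $x$ is semistable. The center acts trivially because $\lambda\in\Lambda$. If $G$ is simply laced, all of $S$ acts trivially by Theorem~\ref{thm:connected}, and Lemmata~\ref{lem:ray} and \ref{lem:effective} give (a). For $F_4$, Proposition~\ref{prop:F4} lets us apply the same lemmata to $2\lambda$. For $G_2$, the semigroup is a finite union of sets defined by inequalities alone \cite{KM1}. So it contains all large multiples of $\lambda$, and Lemma~\ref{lem:effective} applies.

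To deduce (b) we use a standard description of the holes of an affine semigroup (cf.~\cite{Kat}). Put $T=\Tens(G)$. The quotient $\C[\Lambda\cap\cP]/\C[T]$ is a finitely generated $\Lambda$-graded $\C[T]$-module. The graded prime ideals of $\C[T]$ correspond to the faces of $\cP$. A prime filtration therefore writes the set of holes as a finite union of sets $\mu+(T\cap F)$, where $F$ is a face.

Every point of $\cP$ in $\mu+\Z(T\cap F)$ is also a hole, since adding a suitable element of $T$ moves it into $\mu+(T\cap F)$. By (a), each $\lambda\in\Lambda\cap F$ is the difference of the elements $(k+1)\lambda$ and $k\lambda$ of $T\cap F$ for large $k$. Hence
$$\Z(T\cap F)=\Lambda\cap\operatorname{span}F .$$
Thus the holes are exactly the points of $\Lambda\cap\cP$ on the subspaces $\mu+\operatorname{span}F$. These miss the origin, which is not a hole. The complement of a rational affine subspace in a lattice is a finite union of sets each given by one linear inequality. This proves (b).

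Finally, suppose that a long simple root $\alpha$ and a short simple root $\beta$ are joined by a double edge. Let $\omega$ be the fundamental weight belonging to $\alpha$. Then $\nu=2\omega-\alpha-\beta$ is dominant. The multiplicity of $V_{k\nu}$ in $V_{k\omega}\otimes V_{k\omega}$ may be computed in the Levi subgroup of type $B_2$, because $2k\omega-k\nu$ is a sum of its roots. There all three representations are the space of harmonic polynomials of degree $k$ on $\C^5$. The $SO(5)$-invariants of three isotropic vectors are the polynomials in their three scalar products. So the multiplicity is 1 for even $k$ and 0 for odd $k$, as in the example of \cite{KLM3,KM1}. Both (a) and (b) fail on the ray through $(\omega,\omega,\nu^*)$.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $G$ be simply laced and let $\lambda\in\Lambda\cap\cP$. Then $c(k\lambda)=Ck^d+O(k^{d-1})$, where the degree $d$ and the constant $C>0$ do not depend on the residue class of $k$. If the numbers $c(k\lambda)$ are bounded, then $c(\lambda)\neq0$.
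\end{cor}
\begin{proof}
Multiplication by a nonzero invariant section gives $c((k+l)\lambda)\geq c(k\lambda)$ for all $l\geq e^3n_G$. So all constituents of the quasi-polynomial $c(k\lambda)$ have the same leading term. In the bounded case, the polynomial in Lemma~\ref{lem:effective} is a nonzero constant, and its value at $j=0$ is $c(\lambda)$.
\end{proof}

\end{document}
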